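\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ag}[1]{\langle#1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Infinitely many scales of equal strength]{Homogenization of elliptic equations with infinitely many scales of equal strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study elliptic equations whose coefficient is a product of arbitrarily many periodic layers. The layers need not be small, their amplitudes need not decay, and consecutive periods may differ by a factor of two. For layers with reflection symmetry, we prove Harnack and H\"older estimates that are uniform in the number of layers, under a necessary condition on the anisotropy. For self-similar media with cubic symmetry, we obtain an exact anomalous exponent, two-sided heat kernel bounds, and convergence of the renormalized operators to a unique limit. The results hold in every dimension.
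\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivations}
This paper concerns the scalar equation $-\diver(A\nabla u)=F$ in a medium that oscillates periodically at very many scales. For finitely many scales, the effective equation is given by reiterated homogenization \cite{AB96}. Uniform Lipschitz estimates are known with scale separation \cite{NSX20} and, recently, without it \cite{NWXZ26}, with constants depending on the number of scales. Motivated by fractal materials and turbulent diffusion, Shen, Xu and Zhuge \cite{SXZ26} passed to infinitely many scales. They proved homogenization for coefficients $\sum_\ell B_\ell$ with $\sum_\ell\|B_\ell\|_{L^\infty}<\infty$, and obtained rates and Lipschitz estimates under further decay and separation conditions. These coefficients are continuous and uniformly elliptic, so they look constant under sufficient magnification.

A material that looks the same under every magnification is outside this class. Its basic model is
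\begin{equation}\label{WN}
W_N(x)=\exp\Big(\sum_{k=0}^{N-1}U(\rho^kx)\Big),\qquad N\to\infty,
\end{equation}
where $U$ is periodic and $\rho\ge2$ is a fixed integer. In general the ellipticity ratio of $W_N$ grows exponentially, and $W_N$ concentrates on a singular measure. Its $A_2$ constant is then unbounded, so the weighted theory of \cite{FKS82} gives no uniform estimate.

Products with well-separated scales were studied in \cite{JK99}. The closest earlier work is that of Ben Arous and Owhadi \cite{BO03} on perpetual homogenization. For bounded but sufficiently large ratios, they showed that the effective diffusivity decays exponentially with the number of layers. They deduced subdiffusive bounds for exit times, with upper and lower exponents that need not agree. Pointwise estimates in dimension one are in \cite{Owh03}. Two other models with a genuine renormalization are Sierpi\'nski carpets \cite{KZ92,BB99,BBKT10} and self-similar random incompressible flows with a small Hurst exponent \cite{ABK26}.

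To our knowledge, for general $U$ in dimensions $d\ge2$, no uniform Harnack inequality, exact walk dimension or limit operator has been obtained for \eqref{WN}. We obtain all three for symmetric layers, for every ratio $\rho\ge2$ and every amplitude.

\subsection{Set-ups and main results}
Let $(\e_k)_{k\in\Z}$ be scales with $\e_0=1$, and let $U_k:\R^d\to\R$ be $1$-periodic. We assume the following.
\begin{itemize}
\item Bounded ratios: for some integer $\rho\ge2$,
\begin{equation}\label{ratio}
\e_k/\e_{k+1}\in\{2,3,\dots,\rho\}.
\end{equation}
\item Regularity: $U_k=0$ for $k\ge N$, and for some $L>0$ and $\gamma\in(0,1]$,
\begin{equation}\label{reg}
U_k(0)=0,\qquad |U_k(y)-U_k(y')|\le L|y-y'|^\gamma .
\end{equation}
\item Symmetry:
\begin{equation}\label{even}
U_k\text{ is even in each coordinate}.
\end{equation}
\end{itemize}
No estimate will depend on $N$. Define
\[
w_m=\exp\sum_{k<m}U_k(x/\e_k),\qquad \omega_m=\exp\sum_{k\ge m}U_k(x/\e_k),\qquad w=w_m\omega_m,
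\]
and $d\mu=w\,dx$. The series converge locally uniformly by \eqref{reg}. The fine part $\omega_m$ is $\e_m$-periodic. Let $\Ag{\omega_m}$ be its mean and $\widehat A_m$ its homogenized matrix, which is diagonal by \eqref{even}. Our last assumption is
\begin{itemize}
\item Bounded anisotropy: for some $\Lambda\ge1$,
\begin{equation}\label{iso}
\max_i\widehat A_m^{ii}\le\Lambda\min_i\widehat A_m^{ii}\quad\text{for all }m.
\end{equation}
\end{itemize}
It holds with $\Lambda=1$ if the $U_k$ are also invariant under permutations of the coordinates. The diffusion time at scale $r$ is
\[
\Psi(r)=\Psi_m:=\frac{\e_m^2\Ag{\omega_m}}{a_m}\quad\text{for }\e_{m+1}<r\le\e_m,\qquad a_m:=\widehat A_m^{11}.
\]

Our first theorem is the uniform regularity estimate.

\begin{theorem}\label{thm.reg}
Assume \eqref{ratio}--\eqref{iso}. Let $A$ be a measurable matrix field with $\xi\cdot A\xi\ge\Lambda^{-1}w|\xi|^2$ and $|A\xi|\le\Lambda w|\xi|$. Let $B_r$ be any ball.
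\begin{enumerate}
\item If $u\ge0$ and $\diver(A\nabla u)=0$ in $B_{2r}$, then $\sup_{B_r}u\le C\inf_{B_r}u$.
\item If $-\diver(A\nabla u)=fw$ in $B_{2r}$, then for $x,y\in B_r$,
\begin{equation}\label{holder}
|u(x)-u(y)|\le C\Big(\frac{|x-y|}r\Big)^\sigma\Big\{\Big(\fint_{B_{2r}}u^2\,d\mu\Big)^{1/2}+\Psi(r)\|f\|_{L^\infty}\Big\}.
\end{equation}
\end{enumerate}
The constants $C$ and $\sigma>0$ depend only on $d,\rho,L,\gamma$ and $\Lambda$.
\end{theorem}

\begin{remark}
The theorem applies to each $\omega_m$ as well. Conversely, suppose that all the $\omega_m$ satisfy the Harnack inequality with one constant. Letting $r\to\infty$, so do the constant matrices $\widehat A_m$, and this forces \eqref{iso}. Thus \eqref{iso} is necessary.

H\"older continuity cannot be improved to Lipschitz continuity. If $U(y)=\sum_iU^\circ(y_i)$ in \eqref{WN}, there is a solution $h(x_1)=x_1+{}$periodic whose derivative is proportional to $\exp(-\sum_{k<N}U^\circ(\rho^kx_1))$. In general this derivative is unbounded as $N\to\infty$.
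\end{remark}

The next two theorems concern \eqref{WN}. We assume that
\begin{equation}\label{cubic}
\begin{gathered}
U\text{ is H\"older continuous and $1$-periodic},\quad U(0)=0,\\
U\text{ is invariant under the symmetry group of }[-1,1]^d.
\end{gathered}
\end{equation}
Then the homogenized matrix of $W_N$ is a scalar $\widehat a_N$. Put
\[
\tau_N=\Ag{W_N}/\widehat a_N,\qquad V(x)=\sum_{k\ge0}U(\rho^{-k}x).
\]
Let $X_t$ be the diffusion with generator $e^{-V}\diver(e^V\nabla)$, and let $p_t$ be its transition density with respect to $\mu=e^Vdx$.

\begin{theorem}\label{thm.exp}
Assume \eqref{cubic} and let $\rho\ge2$ be any integer. There is $\beta\ge2$ such that
\begin{equation}\label{tau}
C^{-1}\rho^{(\beta-2)N}\le\tau_N\le C\rho^{(\beta-2)N}\quad\text{for all }N\ge0,
\end{equation}
and $\beta>2$ if and only if $V$ is unbounded. For $t\ge\max\{1,|x-y|\}$, with $\zeta=(|x-y|^\beta/t)^{1/(\beta-1)}$,
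\begin{equation}\label{hk}
\frac{C^{-1}e^{-C\zeta}}{\mu(B(x,t^{1/\beta}))}\le p_t(x,y)\le\frac{Ce^{-\zeta/C}}{\mu(B(x,t^{1/\beta}))}.
\end{equation}
Moreover $C^{-1}t^{2/\beta}\le\mathbb E_x|X_t-x|^2\le Ct^{2/\beta}$ for every $x$ and $t\ge1$. Here $C$ depends only on $d,\rho$ and $U$.
\end{theorem}

Our last theorem is the homogenization theorem. For $u\in C(\T^d)$ let
\[
\cE_N(u)=\frac1{\widehat a_N}\int_{\T^d}W_N|\nabla u|^2,
\]
with the value $+\infty$ if $u\notin H^1$.

\begin{theorem}\label{thm.lim}
Under the assumptions of Theorem \ref{thm.exp}, the whole sequence $\cE_N$ $\Gamma$-converges in $C(\T^d)$ to a quadratic form $\cE$. For each $f\in C(\T^d)$, the solutions of
\begin{equation}\label{res}
u_N-\tau_NW_N^{-1}\diver(W_N\nabla u_N)=f\quad\text{in }\T^d
\end{equation}
converge in $C^{\sigma/2}(\T^d)$ to the minimizer of $\cE(u)+\int|u-f|^2d\nu$. Here $\nu$ is the weak limit of $W_N\,dx/\Ag{W_N}$. The domain of $\cE$ is dense in $C(\T^d)$. If $\beta>2$, it contains no nonconstant $C^1$ function.
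\end{theorem}

\begin{remark}
The proofs use the maximum principle, the integrality of the ratios and the reflections \eqref{even}. We do not treat systems or layers without symmetry, and we do not obtain a rate in Theorem \ref{thm.lim}. No symmetry is required in \cite{SXZ26} or \cite{BO03}.
\end{remark}

\subsection{Key ideas in the proofs}
Without scale separation, homogenizing one layer at a time loses a constant factor at every step. We compare two quantities instead: the energy of a cutoff function and the Poincar\'e constant. The first is controlled directly by $\widehat A_m$. The main task is to control the second by $\widehat A_m$ too.

\smallskip\noindent\textbf{Uniform Poincar\'e inequalities.}
Let $\Theta$ be the largest ratio, over all scales, of the Poincar\'e constant to $\Psi_m$. The periodic flux of $\omega_j$ connects two cells in the same row at a cost independent of $\Theta$. The constant $\Theta$ is paid only for entering and leaving the flux in the two end cells. We choose these cells at distance $\e_k\gg\e_j$. Then they carry comparable weights, however much the weight varies between them. This leads to
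\[
\Theta\le\big(C4^{-k}+C_k4^{-j}\big)\Theta+C_j ,
\]
which closes without any smallness assumption. This is the main new step. The telescoping sum in its proof is in the spirit of the multiscale Poincar\'e inequality of \cite{AKM19}.

\smallskip\noindent\textbf{Regularity.}
Smooth cutoffs have too much energy, so the usual Caccioppoli inequality is not available. We replace multiplication by a cutoff with an interpolation on Whitney cubes. This idea is due to Eriksson-Bique \cite{EB26}; we include a proof in our setting.

\smallskip\noindent\textbf{Uniqueness of the limit.}
As in \cite{BBKT10}, we subtract from one subsequential limit the largest possible multiple of another. We then show that the difference vanishes, by a different argument. From a single function that nearly annihilates the difference, we build a whole partition of unity that nearly annihilates it.

\smallskip
Section \ref{sec.PI} proves the Poincar\'e inequality. Theorems \ref{thm.reg}, \ref{thm.exp} and \ref{thm.lim} are proved in Sections \ref{sec.reg}, \ref{sec.exp} and \ref{sec.lim}, respectively.

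\section{Uniform Poincar\'e inequalities}\label{sec.PI}

In this section and the next, constants depend only on $d,\rho,L,\gamma,\Lambda$ and on their subscripts. We write $\asymp$ for comparability up to such constants. Put $E(u;G)=\int_G|\nabla u|^2d\mu$ and $E(u)=E(u;\R^d)$, and let $(u)_G$ be the $\mu$-average over $G$.

The \emph{cells} of level $m$ are $Q_{m,z}=z+[0,\e_m]^d$, $z\in\e_m\Z^d$. We write $u_{m,z}$ for the average of $u$ over $Q_{m,z}$ with weight $\omega_m$. For a cube $Q$, the symbol $Q^*$ denotes a concentric dilate by a bounded factor, which may increase from line to line.

Deleting the layers $k<m$ replaces $w$ by $\omega_m$. This preserves our assumptions and does not change $\omega_j$ or $\Psi_j$ for $j\ge m$.

\subsection{Harmonic coordinates and cutoff functions}
Let $h_m^i$ minimize $\fint_{Q_{m,0}}\omega_m|\nabla h|^2$ among functions for which $h-x_i$ is $\e_m$-periodic with mean zero. The minimum is $\widehat A_m^{ii}$, and $\fint\omega_m\nabla h_m^i=\widehat A_m^{ii}e_i$. By uniqueness and \eqref{even}, $h_m^i$ is odd in $x_i$ and even in the other coordinates. This has two consequences.

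First, $h_m^i=x_i$ on the hyperplanes $x_i\in\e_m\Z$. By the maximum principle, for $t\in\e_m\Z$,
\begin{equation}\label{slab}
t\le x_i\le t+\e_m\quad\Longrightarrow\quad t\le h_m^i(x)\le t+\e_m .
\end{equation}
Second, let $\mathcal T$ be the tube formed by an infinite row of cells of level $m$ in the direction $e_i$. Then
\begin{equation}\label{tube}
\int_{\mathcal T}\omega_m\nabla h_m^i\cdot\nabla\varphi=0\quad\text{for all }\varphi\in H^1(\mathcal T)\text{ with bounded support}.
\end{equation}
To see this, extend $\varphi$ by even reflections across the lateral faces and test the equation over one transversal period.

\begin{lemma}\label{lem.basic}
If $|x-y|\le R\e_m$, then $w_m(x)\le C_Rw_m(y)$. The measure $\mu$ is doubling, and
\begin{equation}\label{mass}
\mu(Q_{m,z})\asymp w_m(z)\e_m^d\Ag{\omega_m}.
\end{equation}
There is $p\ge2$ such that
\begin{equation}\label{Psi}
c(r/R)^p\le\Psi(r)/\Psi(R)\le C(r/R)^2\quad\text{for }r\le R.
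\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $\sum_{k<m}L(R\e_m/\e_k)^\gamma\le CR^\gamma$, and it implies \eqref{mass}. Since $|U_k|\le C$, we have $w_m\asymp w_{m+1}$ and $\omega_m\asymp\omega_{m+1}$. This gives the doubling property. It also gives $\Psi_m\asymp\Psi_{m+1}$, and hence the lower bound in \eqref{Psi}.

Let $j\ge m$, and let $b$ be the mean of $w_j/w_m$ over a period. The first claim applies to $w_j/w_m$, which is therefore nearly constant on cells of level $j$. Using $h_j^1$ as a competitor for $h_m^1$, we get $a_m\le Cba_j$. Similarly $\Ag{\omega_m}\ge cb\Ag{\omega_j}$. Thus $\Psi_j/\e_j^2\le C\Psi_m/\e_m^2$.
\end{proof}

For $z\in\e_m\Z^d$ define
\[
\psi_{m,z}=\prod_{i=1}^d\Big(1-\frac{|h_m^i-z_i|}{\e_m}\Big)_+ .
\]
These functions form a partition of unity. By \eqref{slab}, $\psi_{m,z}$ is supported in $z+[-\e_m,\e_m]^d$. By \eqref{iso} and Lemma \ref{lem.basic},
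\begin{equation}\label{cap}
E(\psi_{m,z})\le Cw_m(z)a_m\e_m^{d-2}\le C\mu(Q_{m,z})/\Psi_m .
\end{equation}

\subsection{Comparison of distant cells}
Let $T_m$ be the best constant in
\[
\inf_{c\in\R}\int_{[0,4\e_m]^d}|u-c|^2\omega_m\le T_m\int_{[0,4\e_m]^d}|\nabla u|^2\omega_m
\]
for $4\e_m$-periodic $u$. Fix $m_0\in\Z$ and put
\[
\Theta=\sup_{m\ge m_0}T_m/\Psi_m .
\]
This number is finite, because $\omega_m=1$ for $m\ge N$.

By even reflection, the same inequality holds without periodicity on each cube of side $2\e_m$ with vertices in $\e_m\Z^d$. Let $m\ge m_0$, and let $B$ be a box made of cells of level $m$, with sides between $2\e_m$ and $R\e_m$. Chaining overlapping cubes and using Lemma \ref{lem.basic}, we get
\begin{equation}\label{box}
\int_B|u-(u)_B|^2d\mu\le C_R\Theta\Psi_mE(u;B).
\end{equation}
In particular, if $Q_{m,y}$ and $Q_{m',y'}$ lie in $B$ and $m'\in\{m,m+1\}$, then
\begin{equation}\label{near}
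\mu(Q_{m,y})\,|u_{m,y}-u_{m',y'}|^2\le C_R\Theta\Psi_mE(u;B).
\end{equation}

In the next lemma, the term containing $\Theta$ involves only the two end cells, and its constant does not depend on their distance.

\begin{lemma}\label{lem.tube}
Let $j\ge m_0$, $z\in\e_j\Z^d$ and $z'=z+M\e_je_i$, where $M\ge1$ is an integer. Let $S$ be the convex hull of $Q=Q_{j,z}$ and $\widetilde Q=Q_{j,z'}$. Then
\[
|u_{j,z}-u_{j,z'}|^2\int_Q\omega_j\le C\Psi_j\Big\{\Theta\int_{Q^*\cup\widetilde Q^*}|\nabla u|^2\omega_j+M\int_S|\nabla u|^2\omega_j\Big\}.
\]
\end{lemma}

\begin{proof}
We may delete the layers $k<j$, translate and rescale. Thus $j=0$, $z=0$ and $w=\omega_0$. The claim becomes
\begin{equation}\label{claim}
a_0|u_{0,0}-u_{0,z'}|^2\le C\Theta E(u;Q^*\cup\widetilde Q^*)+CME(u;S).
\end{equation}
Let $\mathcal T$ be the tube containing $S$, and put
\[
J=\frac{w\nabla h_0^i}{\widehat A_0^{ii}},\qquad \ell(v)=\int_QvJ_i,\qquad \widetilde\ell(v)=\int_{\widetilde Q}vJ_i .
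\]
Then $\ell(1)=\widetilde\ell(1)=1$. The integral of $|J|^2/w$ over a cell equals $1/\widehat A_0^{ii}\le\Lambda/a_0$.

Let $\eta(x)=\min\{\max\{x_i,0\},1\}$. Taking $\varphi=(\eta-\eta(\cdot-z'))u$ in \eqref{tube} gives
\begin{equation}\label{long}
|\ell(u)-\widetilde\ell(u)|^2\le\Big(\int_S|J||\nabla u|\Big)^2\le\frac{CM}{a_0}E(u;S).
\end{equation}
It remains to show that
\begin{equation}\label{trace}
|\ell(u)-u_{0,0}|^2\le\frac{C\Theta}{a_0}E(u;Q^*).
\end{equation}
By periodicity the same bound then holds for $\widetilde\ell$, and \eqref{claim} follows.

Let $v\in H^1(\R^d)$ be supported in a cube $q$ of side at most $2\e_m$. Take $\varphi=(\eta-\eta(x_q))v$ in \eqref{tube}, where $x_q\in q$. Since $\eta$ is Lipschitz,
\begin{equation}\label{gain}
|\ell(v)|=\Big|\int_{\mathcal T}(\eta-\eta(x_q))J\cdot\nabla v\Big|\le C\e_m\Big(\int_q\frac{|J|^2}w\Big)^{1/2}E(v)^{1/2}.
\end{equation}
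Put $u^{(m)}=\sum_yu_{m,y}\psi_{m,y}$. For $m\ge N$ this is the usual multilinear interpolation of cell averages, so $u^{(m)}\to u$ in $L^2_{\rm loc}$. We have
\[
u^{(m+1)}-u^{(m)}=\sum_{y,y'}v_{y,y'},\qquad v_{y,y'}=(u_{m+1,y'}-u_{m,y})\psi_{m,y}\psi_{m+1,y'} .
\]
For each $y$, only boundedly many $y'$ contribute. By \eqref{cap} and \eqref{near},
\[
E(v_{y,y'})\le C\Theta E(u;Q_{m,y}^*).
\]
Apply \eqref{gain} to the terms whose support meets $Q$, and sum by the Cauchy--Schwarz inequality. This gives
\[
|\ell(u^{(m+1)}-u^{(m)})|\le C\e_m\big(\Theta E(u;Q^*)/a_0\big)^{1/2}.
\]
The same argument bounds $\ell(u^{(0)})-u_{0,0}=\sum_y(u_{0,y}-u_{0,0})\ell(\psi_{0,y})$ by $C(\Theta E(u;Q^*)/a_0)^{1/2}$. Summing over $m\ge0$ proves \eqref{trace}.
\end{proof}

\subsection{Closing the estimate}

\begin{theorem}\label{thm.PI}
We have $T_m\le C\Psi_m$ for all $m$. Consequently, for every cube $Q$ of side $r$,
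\begin{equation}\label{PI}
\int_Q|u-(u)_Q|^2d\mu\le C\Psi(r)E(u;2Q),
\end{equation}
and there is a function $0\le\psi_Q\le1$, equal to $1$ on $Q$ and supported in $2Q$, with
\begin{equation}\label{Cap}
E(\psi_Q)\le C\mu(Q)/\Psi(r).
\end{equation}
\end{theorem}

\begin{proof}
Fix $m\ge m_0$. We show that $T_m\le(\Theta/2+C)\Psi_m$. After deleting layers and rescaling, $m=0$ and $w=\omega_0$. Let $u$ be $4$-periodic, $Y=[0,4]^d$ and $E=E(u;Y)$. Let $0<k<j$ be integers to be chosen. All sums below run over the cells in $Y$.

By \eqref{box}, replacing $u$ by its averages on the cells of level $k$ causes a squared $L^2(\mu)$ error of at most $C\Theta\Psi_kE$. There are at most $C_k$ such cells, and their measures are comparable within a factor $C_k$. Since $\omega_k$ is $\e_k$-periodic, $u_{k,z+\e_ke_i}-u_{k,z}$ is an average of $u(\cdot+\e_ke_i)-u$. Joining the cells by paths, we obtain
\begin{equation}\label{step1}
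\int_Y|u-(u)_Y|^2d\mu\le C\Theta\Psi_kE+C_k\sum_{i=1}^d\int_Y|u(x+\e_ke_i)-u(x)|^2d\mu .
\end{equation}

The functions $w/w_k$ and $w_j/w_k$ are $\e_k$-periodic. By Lemma \ref{lem.basic} it follows that
\begin{equation}\label{ends}
w(x+\e_ke_i)\asymp w(x),\qquad w_j(x+\e_ke_i)\asymp w_j(x),
\end{equation}
with constants independent of $j$ and $k$. Using \eqref{box} at level $j$, we get
\[
\int_Y|u(x+\e_ke_i)-u(x)|^2d\mu\le C\Theta\Psi_jE+C\sum_z\mu(Q_{j,z})|u_{j,z+\e_ke_i}-u_{j,z}|^2 .
\]
Apply Lemma \ref{lem.tube} with $M=\e_k/\e_j$, multiply by $w_j(z)$, and sum over $z$. By \eqref{ends}, the end cells contribute at most $C\Theta\Psi_jE$. The sets $S$ contribute at most $C_j\Psi_jE$, because $M\le C_j$ and $C_j^{-1}\le w_j\le C_j$.

Inserting this in \eqref{step1} and using \eqref{Psi}, we arrive at
\[
T_0\le\big(C4^{-k}\Theta+C_k4^{-j}\Theta+C_j\big)\Psi_0 .
\]
Choose $k$ so that $C4^{-k}\le1/4$, and then $j$ so that $C_k4^{-j}\le1/4$. Taking the supremum over $m\ge m_0$ gives $\Theta\le\Theta/2+C$. Hence $\Theta\le C$, independently of $m_0$ and $N$.

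Now let $\e_m\le r/8<\e_{m-1}$. Applying \eqref{box} to the smallest box of cells containing $Q$ gives \eqref{PI}. For $\psi_Q$, take the sum of those $\psi_{m,z}$ whose support meets $Q$.
\end{proof}

\section{Harnack and H\"older estimates}\label{sec.reg}

Let $Q(s)$ denote the cube of half-side $s$ about a fixed point. Subsolutions refer to the operator $-\diver(A\nabla)$.

\subsection{A Caccioppoli inequality}

\begin{lemma}\label{lem.cacc}
Let $v\in H^1(Q(2r))$ be a nonnegative subsolution and let $r\le s<t\le2r$. Then
\[
E(v;Q(s))\le\Big(\frac r{t-s}\Big)^p\frac C{\Psi(r)}\int_{Q(t)}v^2d\mu .
\]
\end{lemma}

\begin{proof}
Take a Whitney decomposition of the interior of $Q(t)$ into cubes $q_i$ of sides $l_i\asymp d_i:=\dist(q_i,\partial Q(t))$. We take the ratios $l_i/d_i$ so small that the following hold. The cube $40q_i$ lies within distance $d_i/2$ of $q_i$. The cubes $40q_i$ have bounded overlap. If $2q_i$ meets $2q_j$, then $l_i\asymp l_j$ and $q_j\subset20q_i$.

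The functions $\varphi_i=\psi_{q_i}/\sum_j\psi_{q_j}$ form a partition of unity, and $E(\varphi_i)\le C\mu(q_i)/\Psi(l_i)$ by \eqref{Cap}. Define
\[
g=\sum_ic_i\varphi_i,\qquad c_i=\begin{cases}(v)_{q_i}&\text{if }d_i\le(t-s)/2,\\0&\text{otherwise}.\end{cases}
\]
Then $g\ge0$, and $g=0$ on $Q(s)$.

On $q_i$ we have $\nabla g=\sum_j(c_j-c_i)\nabla\varphi_j$. If both $c_i$ and $c_j$ are averages, we estimate their difference by \eqref{PI} on $20q_i$; in this case $40q_i\subset Q(t)\setminus Q(s)$. If exactly one is an average, then $l_i\asymp t-s$ and we use Jensen's inequality. Thus
\begin{equation}\label{blend}
E(g;Q(t))\le CE(v;Q(t)\setminus Q(s))+\frac C{\Psi(t-s)}\int_{Q(t)}v^2d\mu .
\end{equation}
Near the boundary, \eqref{PI} also gives $\int_{q_i}|g-v|^2d\mu\le C\Psi(l_i)E(v;40q_i)$. By \eqref{Psi}, the function $(g-v)/\dist(\cdot,\partial Q(t))$ is square integrable. Since $w$ is continuous and positive, it follows that $g-v\in H_0^1(Q(t))$.

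Testing with $(v-g)_+$ yields $E(v;Q(s))\le CE(g;Q(t))$. By \eqref{blend}, \eqref{Psi} and hole filling, there is $\vartheta<1$ such that
\[
E(v;Q(s))\le\vartheta E(v;Q(t))+\Big(\frac r{t-s}\Big)^p\frac C{\Psi(r)}\int_{Q(t)}v^2d\mu .
\]
The standard iteration lemma \cite[Chapter V, Lemma 3.1]{Gia83} removes the first term on the right.
\end{proof}

\subsection{The iteration of De Giorgi and Moser}

\begin{proof}[Proof of Theorem \ref{thm.reg}]
\emph{Step 1: local boundedness.} By doubling, there is $n$ such that $\mu(q)\ge c(l/r)^n\mu(Q(r))$ for cubes $q$ of side $l\le r$ that meet $Q(2r)$. Let $v,s,t$ be as in Lemma \ref{lem.cacc}, and put
\[
\delta=\frac{\mu(\{v>0\}\cap Q(t))}{\mu(Q(r))},\qquad l=C_0r\delta^{1/n}.
\]
Suppose first that $l\le(t-s)/4$. Cover $Q(s)$ by a grid of cubes $q$ of side $l$. If $C_0$ is large, then $v$ vanishes on half of the measure of each $q$. By \eqref{PI} and \eqref{Psi},
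\begin{equation}\label{FK}
\int_{Q(s)}v^2d\mu\le C\delta^{2/n}\Psi(r)E\big(v;Q(\tfrac{s+t}2)\big).
\end{equation}
Lemma \ref{lem.cacc} then gives
\[
\int_{Q(s)}v^2d\mu\le C\delta^{2/n}\Big(\frac r{t-s}\Big)^p\int_{Q(t)}v^2d\mu .
\]
If $l>(t-s)/4$, this last inequality is trivial.

Let $u$ be a subsolution. Apply the inequality to $v=(u-k)_+$ and bound $\delta$ by Chebyshev's inequality. With $I(k,s)=\mu(Q(r))^{-1}\int_{Q(s)}(u-k)_+^2d\mu$, we obtain for $k'<k$
\[
I(k,s)\le C\Big(\frac r{t-s}\Big)^p(k-k')^{-4/n}I(k',t)^{1+2/n}.
\]
De Giorgi's iteration gives $\sup_{Q(s)}u\le C(r/(t-s))^{pn/4}I(0,t)^{1/2}$. By Young's inequality and the iteration lemma used above, for every $\alpha\in(0,2]$,
\begin{equation}\label{mv}
\sup_{Q(r)}u\le C_\alpha\Big(\fint_{Q(2r)}u_+^\alpha\,d\mu\Big)^{1/\alpha}.
\end{equation}

\emph{Step 2: the Harnack inequality.} Let $u$ be a solution that is bounded below by a positive constant. Let $q$ be a cube of side $l$ such that $4q$ lies in the domain. Testing with $\psi_{2q}^2/u$ gives
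\[
E(\log u;2q)\le CE(\psi_{2q})\le C\mu(q)/\Psi(l).
\]
By \eqref{PI}, $\log u$ has bounded mean oscillation with respect to the doubling measure $\mu$. The John--Nirenberg inequality gives $\alpha>0$ with $\fint u^\alpha d\mu\fint u^{-\alpha}d\mu\le C$ on interior cubes. Both $u$ and $1/u$ are subsolutions, so \eqref{mv} gives the Harnack inequality on interior cubes. A covering argument gives (1). For $u\ge0$, add a constant and let it tend to zero.

\emph{Step 3: the source term.} Let $v\in H_0^1(Q(r))$ solve $-\diver(A\nabla v)=fw$. Put $v_k=(v-k)_+$ for $k\ge0$, extended by zero, and $\delta_k=\mu(\{v_k>0\})/\mu(Q(r))$. The covering argument for \eqref{FK} now needs no restriction on $l$, and gives
\[
\int v_k^2d\mu\le C\delta_k^{2/n}\Psi(r)E(v_k).
\]
The equation gives $E(v_k)\le C\|f\|_{L^\infty}\int v_k\,d\mu$. Hence, for $k'>k$,
\[
(k'-k)\delta_{k'}^{1/2}\le C\Psi(r)\|f\|_{L^\infty}\delta_k^{1/2+2/n}.
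\]
Iterating, and arguing in the same way for $-v$, we obtain $\|v\|_{L^\infty}\le C\Psi(r)\|f\|_{L^\infty}$.

If $u$ is as in (2), apply the Harnack inequality to $\sup(u-v)-(u-v)$ and $(u-v)-\inf(u-v)$. On interior cubes this gives, for some $\vartheta<1$,
\[
\osc_{Q(r/2)}u\le\vartheta\osc_{Q(r)}u+C\Psi(r)\|f\|_{L^\infty}.
\]
Iteration with \eqref{Psi}, together with \eqref{mv}, proves \eqref{holder}.
\end{proof}

\section{The anomalous exponent}\label{sec.exp}

From now on we assume \eqref{cubic} and take $\e_k=\rho^{-k}$. Constants depend on $d,\rho$ and $U$. Both $W_N$ and $e^V$ satisfy \eqref{ratio}--\eqref{iso}.

We use the Ruelle--Perron--Frobenius theorem \cite{Wal78} for the operator
\[
\cL f(x)=\rho^{-d}\sum_{y\in\T^d:\ \rho y=x}e^{U(y)}f(y).
\]
It provides $\lambda_0>0$, a positive continuous function $\phi$ and a probability measure $\nu$ such that $\cL\phi=\lambda_0\phi$ and
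\begin{equation}\label{RPF}
\lambda_0^{-N}\cL^Nf\to\phi\int f\,d\nu\quad\text{uniformly, for each }f\in C(\T^d).
\end{equation}
Taking $f=1$ shows that $\phi$ has the symmetries of $U$. A change of variables gives
\begin{equation}\label{dual}
\int_{\T^d}W_N(x)f(x)F(\rho^Nx)\,dx=\int_{\T^d}F\,\cL^Nf\,dx .
\end{equation}
Hence $\Ag{W_N}\asymp\lambda_0^N$, and $\mu_N:=W_N\,dx/\Ag{W_N}$ converges weakly to $\nu$. By \eqref{mass},
\begin{equation}\label{gibbs}
\nu(Q_{m,z})\asymp\rho^{-md}\lambda_0^{-m}W_m(z).
\end{equation}
In particular $\nu$ is doubling, so it gives no mass to hyperplanes.

\begin{proof}[Proof of Theorem \ref{thm.exp}]
\emph{Step 1: the exponent.} Let $b_M$ be the minimum of
\[
\rho^{-M(d-2)}\sum_{z\in\e_M\Z^d\cap[0,1)^d}\ \sum_{i=1}^dW_M(z)|g(z+\e_Me_i)-g(z)|^2
\]
over functions $g$ on $\e_M\Z^d$ for which $g-z_1$ is $1$-periodic. For $w=W_{N+M}$ we have
\[
\mu(Q_{M,z})/\Psi_M\asymp\widehat a_N\rho^{-M(d-2)}W_M(z).
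\]
Taking $g(z)=(h_0^1)_{M,z}$ and using \eqref{near} with $\Theta\le C$ gives $\widehat a_Nb_M\le C\widehat a_{N+M}$. Conversely, $\sum_zg(z)\psi_{M,z}$ is a competitor for $h_0^1$, so \eqref{cap} gives $\widehat a_{N+M}\le C\widehat a_Nb_M$.

The case $N=0$ shows that $b_M\asymp\widehat a_M$. Therefore $\widehat a_{N+M}\asymp\widehat a_N\widehat a_M$. By Fekete's lemma, applied in both directions, $\widehat a_N\asymp\lambda^N$ for some $\lambda>0$. Since $\widehat a_N\le\Ag{W_N}$, we have $\lambda\le\lambda_0$. This proves \eqref{tau} with $\rho^{\beta-2}=\lambda_0/\lambda$.

\emph{Step 2: the case $\beta=2$.} We have $\log W_N(x)=V(\rho^{N-1}x)-V(x/\rho)$. So $V$ is bounded if and only if $W_N\asymp1$, and in this case $\beta=2$.

Conversely, assume $\beta=2$. Put
\[
\widetilde W_N(x)=\lambda_0^{-N}W_N(x)\phi(x)/\phi(\rho^Nx).
\]
Let $\widetilde a_N$ be its homogenized coefficient and $\widetilde h_N$ its first harmonic coordinate. Then $\widetilde a_N\asymp1$ and $\widetilde W_{N+m}(x)=\widetilde W_m(x)\widetilde W_N(\rho^mx)$. By \eqref{dual}, $\int\widetilde W_m(x)F(\rho^mx)\,dx=\int F$.

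Thus the competitor $v(x)=\rho^{-m}\widetilde h_N(\rho^mx)$ has energy exactly $\widetilde a_N$ for the weight $\widetilde W_{N+m}$. It follows that $\widetilde a_N$ decreases to a limit $\widetilde a_\infty>0$. It also follows that $v-\widetilde h_{N+m}$ has energy $\widetilde a_N-\widetilde a_{N+m}$. For smooth periodic $\varphi$, we deduce
\[
\Big|\int_{\T^d}\widetilde W_m(x)\nabla\varphi(x)\cdot(\widetilde W_N\nabla\widetilde h_N)(\rho^mx)\,dx\Big|\le(\widetilde a_N-\widetilde a_\infty)^{1/2}\|\nabla\varphi\|_{L^\infty}.
\]
As $m\to\infty$, the integral tends to $\widetilde a_N\int\partial_1\varphi\,\phi\,d\nu$, by \eqref{RPF} and \eqref{dual}. Letting $N\to\infty$ gives $\partial_1(\phi\nu)=0$. By symmetry, $\phi\nu$ is a multiple of Lebesgue measure. Then \eqref{gibbs} gives $W_m\asymp\lambda_0^m$. Since $W_m(0)=1$, we have $\lambda_0=1$, and $V$ is bounded.

\emph{Step 3: the heat kernel.} Take $w=e^V$. By Step 1, $\Psi(r)\asymp F(r):=\max\{r^2,r^\beta\}$. By \eqref{PI} and \eqref{Cap}, the capacity of $B_r$ in $B_{2r}$ is comparable to $\mu(B_r)/F(r)$.

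We now use the following theorem \cite{GT12,GH14}. Consider a regular strongly local Dirichlet form on an unbounded geodesic space with compact closed balls and a doubling measure. If the elliptic Harnack inequality and the above capacity estimate hold, then the heat kernel is bounded above and below by expressions of the form
\[
\frac{c_1}{\mu(B(x,F^{-1}(t)))}\exp\Big\{-c_2\sup_{s>0}\Big(\frac{c_3|x-y|}s-\frac t{F(s)}\Big)\Big\}.
\]
The Harnack inequality is Theorem \ref{thm.reg}. Evaluating the supremum gives \eqref{hk}. Integrating the upper bound over dyadic annuli gives $\mathbb E_x|X_t-x|^2\le Ct^{2/\beta}$ for $t\ge1$. Integrating the lower bound over $B(x,t^{1/\beta})\setminus B(x,t^{1/\beta}/2)$ gives the reverse inequality.
\end{proof}

\section{The renormalized limit}\label{sec.lim}

Every subsequence of $\cE_N$ has a further subsequence that $\Gamma$-converges in $C(\T^d)$, and the limit is a lower semicontinuous quadratic form \cite{DM93}. It suffices to show that the limit does not depend on the subsequence. We first fix one limit $\cE$, with domain $\cF$, and let $N$ run along the corresponding subsequence.

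\subsection{Properties of a subsequential limit}
Let $\Gamma_N(u,v)=\widehat a_N^{-1}W_N\nabla u\cdot\nabla v\,dx$ and $\Gamma_N(u)=\Gamma_N(u,u)$. For $w=W_N$ we have $\Psi_0=\tau_N$. By \eqref{tau},
\begin{equation}\label{scale}
\Psi(r)/\tau_N\asymp r^\beta\quad\text{for }\rho^{-N}\le r\le1 .
\end{equation}
For fixed $m$, the functions $\psi_{m,z}$ are equicontinuous in $N$, by \eqref{slab} and Theorem \ref{thm.reg}. Passing to a further subsequence, we obtain partitions of unity in $\cF$, still denoted $\psi_{m,z}$, with the same supports and
\begin{equation}\label{limcap}
\cE(\psi_{m,z})\le C\rho^{\beta m}\nu(Q_{m,z}).
\end{equation}
In particular $\cF$ is dense in $C(\T^d)$.

\begin{lemma}\label{lem.meas}
There is a symmetric bilinear map $\Gamma$ from $\cF\times\cF$ to signed measures, with $\Gamma(u):=\Gamma(u,u)\ge0$ of total mass $\cE(u)$, that has the following properties.
\begin{enumerate}
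\item If $\Phi$ is smooth and $u^1,\dots,u^k,v\in\cF$, then $\Phi(u^1,\dots,u^k)\in\cF$ and
\[
\Gamma(\Phi(u^1,\dots,u^k),v)=\sum_i\partial_i\Phi\,\Gamma(u^i,v).
\]
Also, $\Gamma(u)$ vanishes on any open set on which $u$ is constant.
\item The space $\cF$ and the map $u\mapsto W_M^{-1}\Gamma(u)$ are compatible with translations by $\rho^{-M}\Z^d$ and with the symmetries of the cube. That is, transforming $u$ transforms this measure in the same way.
\item For each closed cube $Q$ of side $r\le1$, with averages now taken with respect to $\nu$,
\begin{equation}\label{limPI}
\int_Q|u-(u)_Q|^2d\nu\le Cr^\beta\,\Gamma(u)(2Q).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Call $(v_N)$ \emph{null} if $v_N\to0$ uniformly and $\cE_N(v_N)$ is bounded. Let $u_N\to u$ uniformly with bounded energy. Then $(u_N)$ is a recovery sequence, meaning that $\cE_N(u_N)\to\cE(u)$, if and only if $\cE_N(u_N,v_N)\to0$ for all null sequences. For necessity, use $\liminf\cE_N(u_N+tv_N)\ge\cE(u)$ for all real $t$. For sufficiency, take for $v_N$ the difference between a recovery sequence and $u_N$.

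Let $u_N$ and $\varphi_N$ be recovery sequences for $u,\varphi\in\cF$, and let $v_N$ be null. Then
\[
\int\varphi_N\,d\Gamma_N(u_N,v_N)=\cE_N(u_N,\varphi_Nv_N)-\int v_N\,d\Gamma_N(u_N,\varphi_N)\to0 .
\]
Since $\cF$ is dense, $\Gamma_N(u_N,v_N)\to0$ weakly as measures. By the criterion above, smooth functions of recovery sequences are recovery sequences. So are their images under the maps in (2), since these maps multiply $W_N$ by a continuous function independent of $N\ge M$.

It follows that
\[
\int\varphi_N\,d\Gamma_N(u_N)=\cE_N(u_N,u_N\varphi_N)-\tfrac12\cE_N(u_N^2,\varphi_N)\to\cE(u,u\varphi)-\tfrac12\cE(u^2,\varphi).
\]
Hence $\Gamma_N(u_N)$ converges weakly to a measure $\Gamma(u)$ that depends only on $u$. The chain rule and (2) pass to the limit. So does \eqref{PI}, which gives (3) by \eqref{scale}.

Finally, if $u\varphi=0$, then $\varphi\Gamma(u)+u\Gamma(u,\varphi)=0$. The two terms are carried by disjoint sets, so $\varphi\Gamma(u)=0$. This proves the second statement in (1).
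\end{proof}

For $u\in C(\T^d)$ put
\[
\mathsf E_m(u)=\rho^{\beta m}\sum_{z,i}\nu(Q_{m,z})\,\big|(u)_{Q_{m,z+\e_me_i}}-(u)_{Q_{m,z}}\big|^2 .
\]
By \eqref{limPI}, $\mathsf E_m(u)\le C\cE(u)$. The functions $\sum_z(u)_{Q_{m,z}}\psi_{m,z}$ converge uniformly to $u$. By \eqref{limcap} and locality, their energy is at most $C\mathsf E_m(u)$. Therefore
\begin{equation}\label{disc}
c\sup_m\mathsf E_m(u)\le\cE(u)\le C\liminf_{m\to\infty}\mathsf E_m(u).
\end{equation}
So all subsequential limits have the same domain and are mutually comparable.

The form $\cE$ is closable in $L^2(\nu)$. Indeed, if $v_k$ is $\cE$-Cauchy and $v_k\to0$ in $L^2(\nu)$, then
\[
\mathsf E_m(v_k)=\lim_l\mathsf E_m(v_k-v_l)\le C\limsup_l\cE(v_k-v_l),
\]
and \eqref{disc} gives $\cE(v_k)\to0$. Thus the completion $H$ of $\cF$ for $\cE+\|\cdot\|_{L^2(\nu)}^2$ is a subspace of $L^2(\nu)$.

The solution $u_N$ of \eqref{res} minimizes $\cE_N(u)+\int|u-f|^2d\mu_N$, and $|u_N|\le\|f\|_{L^\infty}$. By Theorem \ref{thm.reg}, $u_N$ is bounded in $C^\sigma$. Hence $u_N$ converges in $C^{\sigma/2}$ to the unique minimizer $Gf$ of the limit functional. The inner product of $Gf$ and $v$ in $H$ is $\int fv\,d\nu$, so the functions $Gf$ are dense in $H$. Passing to the limit in \eqref{holder} and using \eqref{limPI}, we find that $u=Gf$ satisfies
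\begin{equation}\label{limH}
r^\sigma[u]_{C^\sigma(9Q)}\le C\Big(\frac{r^\beta\,\Gamma(u)(Q^*)}{\nu(Q)}\Big)^{1/2}+Cr^\beta\|f\|_{L^\infty}
\end{equation}
for all small cubes $Q$ of side $r$.

\subsection{Uniqueness}

\begin{lemma}\label{lem.uniq}
Any two subsequential limits $\cE$ and $\cE'$ are proportional.
\end{lemma}

\begin{proof}
Let $\kappa$ be the infimum of $\cE'(u)/\cE(u)$ over nonconstant $u\in\cF$. Put $\cD=\cE'-\kappa\cE$ and $\Gamma_\cD=\Gamma'-\kappa\Gamma$. Then $0\le\cD\le C\cE$, and $\Gamma_\cD$ has properties (1) and (2) of Lemma \ref{lem.meas}. The chain rule gives
\[
0\le\cD(\varphi\cos tu)+\cD(\varphi\sin tu)=\cD(\varphi)+t^2\int\varphi^2\,d\Gamma_\cD(u).
\]
Letting $t\to\infty$ shows that $\Gamma_\cD(u)\ge0$.

Fix $\theta\in(0,1)$. We will prove that $\cD\le C\theta\cE$, with $C$ independent of $\theta$, which implies the lemma. Put $\Gamma_\theta=\Gamma+\theta^{-1}\Gamma_\cD$. By the definition of $\kappa$ and density, there is a nonconstant $u=Gf$ with $\cD(u)\le\theta\cE(u)$.

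\emph{Step 1: a good cell.} Let $r=\rho^{-m}$. For all large $m$, summing over the cells $Q$ of level $m$ and using \eqref{disc}, we have
\[
\sum_Q\Big\{\Gamma_\theta(u)(Q^*)+r^\beta\nu(Q)\|f\|_{L^\infty}^2\Big\}\le C\cE(u)\le C\sum_Qr^{-\beta}\nu(Q)(\osc_{3Q}u)^2 .
\]
So there is a cell $Q$ with $\osc_{3Q}u>0$ for which the term on the left is at most $C$ times the term on the right. Multiply $u$ and $f$ by a constant so that $\osc_{3Q}u=1$. By \eqref{limH} and \eqref{gibbs},
\begin{equation}\label{good}
[u]_{C^\sigma(9Q)}\le Cr^{-\sigma},\qquad \int_{Q^*}W_m^{-1}\,d\Gamma_\theta(u)\le CK,
\end{equation}
where $K=r^{d-\beta}\lambda_0^{-m}$. Subtracting a constant, we may also assume $|u|\le C$ on $9Q$.

\emph{Step 2: approximate coordinates.} Let $\overline u$ be a mollification of $u$ at scale $\delta r$. By \eqref{good}, we can fix $\delta$ so small that $\osc_{3Q}\overline u\ge1/2$. Then $\xi=\nabla\overline u(x_0)$ satisfies $|\xi|\ge c/r$ at some $x_0\in3Q$. Also $|\nabla^2\overline u|\le Cr^{-2}$ on $5Q$.

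Let $k\le l$ be integers, and put $s=\rho^{-k}r$ and $M=m+l$. Replace the convolution defining $\overline u$ by its Riemann sum over $\rho^{-M}\Z^d$. The result $v$ is a linear combination of translates of $u$, so $v\in\cF$. By \eqref{good}, $|v-\overline u|\le C\rho^{-l\sigma}$ on $5Q$.

Let $y\in\rho^{-M}\Z^d$ be a point nearest to $x_0$. For $x\in P:=[-3s,3s]^d$,
\[
|v(y+x)-v(y)-\xi\cdot x|\le C(\rho^{-2k}+\rho^{-l\sigma}).
\]
Since $|\xi|s\ge c\rho^{-k}$, we can fix $k$, and then $l$, so that the right side is at most $|\xi|s/(10\sqrt d)$. These choices do not depend on $\theta$ or $m$, and we absorb them in the constants.

Choose $i$ with $|\xi_i|\ge|\xi|/\sqrt d$, and let $R_i$ be the reflection in the $i$th coordinate. The function
\[
g_i(x)=\frac{v(y+x)-v(y+R_ix)}{2\xi_is}
\]
satisfies $|g_i-x_i/s|\le1/10$ on $P$. Permuting the coordinates gives such a function for every index. We have $W_M\asymp W_m$ and $|\xi_i|s\ge c$. By \eqref{good} and Lemma \ref{lem.meas}(2),
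\begin{equation}\label{coord}
\int_PW_M^{-1}\,d\Gamma_\theta(g_i)\le CK\quad\text{for }i=1,\dots,d .
\end{equation}

\emph{Step 3: a partition of unity.} Let $\chi$ be smooth, with $0\le\chi\le1$, equal to $1$ on $[-1.1,1.1]$ and supported in $[-1.5,1.5]$. Define $\psi=\prod_i\chi(g_i)$ on $P$, and $\psi=0$ on $\T^d\setminus P$. Then $\psi=1$ on $[-s,s]^d$, and $\psi$ is supported in $[-1.6s,1.6s]^d$.

We can write $\psi=\psi'\prod_i\chi(g_i)$, where $\psi'\in\cF$ equals $1$ on $[-2s,2s]^d$ and is supported in the interior of $P$. Hence $\psi\in\cF$. By locality and the chain rule, $\psi$ satisfies \eqref{coord}.

For $z\in s\Z^d$ put $\varphi_z=\psi(\cdot-z)/\sum_{z'}\psi(\cdot-z')$. This is a partition of unity in $\cF$. By Lemma \ref{lem.meas}(2) and \eqref{gibbs},
\begin{equation}\label{newcap}
\cE(\varphi_z)+\theta^{-1}\cD(\varphi_z)\le CKW_M(z)\le Cs^{-\beta}\nu(Q_{m+k,z}).
\end{equation}

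\emph{Step 4: conclusion.} Let $g\in\cF$ be arbitrary, and put $g^s=\sum_z(g)_{Q_{m+k,z}}\varphi_z$. By locality, \eqref{newcap} and \eqref{disc},
\[
\cE(g^s)+\theta^{-1}\cD(g^s)\le C\mathsf E_{m+k}(g)\le C\cE(g).
\]
As $m\to\infty$, $g^s\to g$ uniformly, and therefore weakly in $H$. The form $\cD$ is bounded and nonnegative on $H$, so it is weakly lower semicontinuous. Thus $\cD(g)\le C\theta\cE(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lim}]
Let $\mathcal S$ be the set of continuous maps $F:\T^d\to\{|z|=1\}\subset\mathbb C$ that are homotopic to $e^{2\pi ix_1}$. Define the energy of $F$ as the sum of the energies of its real and imaginary parts. Every such map is $e^{2\pi ih}$ with $h-x_1$ periodic. So the minimum of $\cE_N$ over $\mathcal S$ is $4\pi^2$, and it is attained when $h$ is the harmonic coordinate.

These minimizers are equicontinuous by Theorem \ref{thm.reg}. Hence $\inf_{\mathcal S}\cE\le4\pi^2$ for every subsequential limit $\cE$. Conversely, let $F_N$ be a recovery sequence for $F\in\mathcal S$. For large $N$ we have $F_N/|F_N|\in\mathcal S$, and its energy is at most $(1+o(1))\cE_N(F_N)$. Therefore $\inf_{\mathcal S}\cE=4\pi^2$.

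The constant of proportionality in Lemma \ref{lem.uniq} is thus equal to one. So the whole sequence $\cE_N$ converges, and so do the solutions of \eqref{res}. The density of $\cF$ was proved above.

Finally, let $u\in C^1(\T^d)$. Since $\nu$ is doubling, summing \eqref{limPI} over the cells of side $r$ gives
\[
\cE(u)\ge cr^{2-\beta}\Big(\int_{\T^d}|\nabla u|^2d\nu-o(1)\Big)\quad\text{as }r\to0 .
\]
The measure $\nu$ has full support. If $\beta>2$ and $u$ is not constant, it follows that $\cE(u)=\infty$.
\end{proof}

\end{document}
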